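\documentclass[a4paper,11pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage{microtype}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Balanced tree codings for building universal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Chung and Graham asked in 1978 how few edges a graph can have if it
  contains every tree with $n$ vertices.
  The answer is known to lie between $n \ln n - O(n)$ and roughly
  $2.88\, n \ln n$.
  We determine it asymptotically, by constructing such a graph with
  exactly $n$ vertices and $n \ln n + O(n \log \log n)$ edges.
  Our main tools are a balanced version of the succinct tree coding
  that Jurdzi\'nski and Lazi\'c devised for solving parity games, and a
  harmonic rule for sharing an interval.
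\end{abstract}

\section{Introduction}

\subsection{Universal graphs for trees}

A graph is \emph{universal} for the trees with $n$ vertices if each of
those trees is isomorphic to a subgraph of it.
The complete graph is an example, but a wasteful one.
How many of its edges are really needed?
We write $s(n)$ for the least number of edges in a universal graph, and
$s^*(n)$ for the least number in one that has exactly $n$ vertices.
In the latter variant every tree must be a spanning tree, so an
embedding may not leave a single vertex unused.
Clearly $s(n) \leq s^*(n)$.

Stars are the basic obstacle.
A tree may contain $k$ disjoint stars of size about $n/k$, so for
every~$k$ a universal graph needs $k$ vertices of degree about $n/k$.
Summing the harmonic series suggests that $n \ln n$ edges are necessary.
The question is whether all the other trees can be accommodated at a
negligible extra cost.

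The problem goes back to Chung and Graham~\cite{CG78}, who proved a
lower bound of order $n \log n$ and later gave a construction of the
same order~\cite{CG83}.
Kaul, Kim and Wood~\cite{KKW25} repaired an error in the analysis of
that construction and obtained a bound of about $4.04\, n \ln n$.
The best bounds known to us are
\[
  n \ln n - O(n) \;\leq\; s^*(n) \;\leq\;
  \frac{19}{6 \ln 3}\, n \ln n + O(n)\,,
\]
where the lower one is due to Gy\H{o}ri et al.~\cite{GLST25} and the
upper one to Becker, Panagiotou and Pasch~\cite{BPP26}.
The leading constant, between $1$ and about $2.88$, has remained open.

We use $\lg$ for the binary logarithm and $\ln$ for the natural one.
Two binary strings are \emph{comparable} if one is a prefix of the
other, possibly equal to it.

\subsection{Tree codings}

Our starting point is a lemma from a different area.
For their parity game algorithm, Jurdzi\'nski and Lazi\'c~\cite{JL17}
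showed that the branching directions of an ordered tree with $\ell$
leaves can be renamed by binary strings, preserving their order, so that
at most $\lceil \lg \ell \rceil$ bits occur along any path.
Their proof halves the weight repeatedly.
The median branch receives the empty string, and the strings of the
branches to its left and right start with $0$ and $1$, respectively.
The set of available strings is thus fixed in advance, the assignment
adapts to the tree, and heavy branches get short strings.

A universal graph needs just such a mechanism: its few vertices of high
degree are fixed in advance, and the heavy vertices of every tree must
be steered to them.
Applied directly, however, halving is too expensive.
A string of length~$d$ has to serve a $2^{-d}$ share of the tree and
there are $2^d$ such strings.
Each length therefore costs $n$ edges, for a total of
$n \lg n \approx 1.44\, n \ln n$.
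A further constant factor is lost because deleting one vertex need not
split a tree into equal halves.

\subsection{Our contribution}

We show that both losses can be avoided.

\begin{theorem}[Size of universal graphs]
  \label{theorem:main}
  We have
  \[
    n \ln n - 2n \;\leq\; s(n) \;\leq\; s^*(n) \;\leq\;
    n \ln n + O(n \log \log n)\,.
  \]
\end{theorem}

This settles the asymptotics of both variants of the problem.
The new part is the upper bound; the order of the second term remains
open.

More technically, we reduce a tree to a small weighted forest, whose
nodes own the rest of the tree in small pieces.
We code that forest by the halving method of~\cite{JL17}, but with a
much thicker median.
At each step the empty string goes to about $\lg^3 n$ of the heaviest
nodes, and to $O(\log n)$ separating nodes that make the split exact.
We call the result a \emph{balanced coding}.
Heavy nodes outnumber separating ones so greatly that the latter carry
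little weight and are cheap to serve.
Moreover, the heavy nodes along each branch of the coding come sorted by
weight.
That lets us give them neighbourhoods whose sizes follow the harmonic
series rather than powers of two, and still fill the graph exactly.

\subsection{Related work}

The closest constructions are those of~\cite{CG83,KKW25,BPP26}, which
split a tree recursively into two or three parts by deleting a bounded
number of vertices.
Lemma~\ref{lemma:halving} below belongs to that tradition, and we claim
no novelty for it.
Separators that balance several quantities at once were used by Bhatt et
al.~\cite{BCLR89} to build universal graphs for trees of bounded degree.
We obtain ours from the Hobby--Rice theorem~\cite{HR65}, which is stated
in the Appendix.
The partitions in Lemma~\ref{lemma:sharing} follow the rule familiar
from Fink's cake-cutting protocol~\cite{Fin64} and from reservoir
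sampling~\cite{Vit85}.

Sparse universal graphs are also known for larger classes, such as
planar graphs~\cite{EJM20} and proper minor-closed
classes~\cite{DGJMMW26}.
Those results concern the exponent of~$n$, and they do not bear on the
leading constant for trees.

\section{Halving and sharing}

The two lemmas of this section are independent of each other and of the
rest of the construction.

What does plain halving give for forests?
If the binary strings of length less than~$k$ are listed in the order
of~\cite{JL17}, in which $0\cdots$ precedes the empty string and
$1\cdots$ follows it, then those of length~$d$ occupy the odd multiples
of $2^{k-1-d}$.
So we may work with positive integers instead of strings, and regard $x$
as short if $\nu(x)$, the largest power of two dividing~$x$, is large.

\begin{lemma}[Halving]
  \label{lemma:halving}
  Let $F$ be a forest with $\ell \geq 1$ vertices.
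  \begin{enumerate}
  \item
    The vertices of $F$ can be listed so that in every initial segment
    at most $\lg \ell$ vertices have a neighbour outside the segment.
  \item
    The vertices of $F$ can be mapped bijectively to any $\ell$
    consecutive positive integers so that the ends of every edge go to
    integers $x, x'$ with $|x - x'| < 8 \max\{\nu(x), \nu(x')\}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Every tree has a \emph{centroid}, a vertex whose deletion leaves
  components of at most half the size.
  The components of $F$ are \emph{pieces}, and so, recursively, are the
  components left by deleting a chosen centroid from a piece.
  Every edge joins the centroid of some piece to another vertex of that
  piece.
  \begin{enumerate}
  \item
    List the components one after another, and list each piece with its
    centroid first, followed by its subpieces.
    A vertex of an initial segment with a neighbour outside is the
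    centroid of a piece that the segment splits.
    The split pieces are nested, have at least two vertices, and at least
    halve in size from one to the next.
    Hence there are at most $\lg \ell$ of them.

  \item
    We give each piece with $k$ vertices, where $2^j \leq k < 2^{j+1}$, a
    set $P$ of $k$ integers obtained from an interval by deleting some
    multiples of~$2^j$.
    The components of $F$ get consecutive intervals.
    If $k = 1$ then there is nothing more to do.
    Otherwise only even numbers have been deleted, so the smallest
    interval containing $P$ has at least $k$ and fewer than $2k$
    elements.
    It contains an odd multiple $x$ of $2^{j-1}$, which must be in~$P$.
    Map the centroid to~$x$.
    All of $P$ is at distance less than $2k < 8\nu(x)$ from~$x$.
    Divide $P \setminus \{x\}$ into consecutive runs for the subpieces.
    They have fewer than $2^j$ vertices each, and all deleted numbers
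    are multiples of $2^{j-1}$, so the invariant is preserved.
    \qedhere
  \end{enumerate}
\end{proof}

Part~2 already yields $s^*(n) = O(n \log n)$, with a poor constant.
We use it only for forests of polylogarithmic size.

Where does the natural logarithm come from?
As a warm-up, suppose that guests arrive one by one to share a cake, and
that the $k$-th of them takes a $1/k$ fraction of every earlier guest's
portion.
The portions are equal at all times, and the $k$-th guest never holds
anything outside the set of size $1/k$ that she started with.
By averaging over time, the same sets can deliver any non-increasing
sequence of portions.
We need a weighted form of this observation.

\begin{lemma}[Harmonic sharing]
  \label{lemma:sharing}
  Let $\omega_1, \dots, \omega_L$ be positive, and let
  $\Omega_k = \omega_1 + \dots + \omega_k$.
  There are sets $X_1, \dots, X_L \subseteq (0, 1]$, each a union of at
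  most $L^2$ intervals, with the following properties.
  \begin{enumerate}
  \item
    Their measures satisfy
    $\sum_i |X_i| \leq 1 + \ln(\Omega_L / \omega_1)$.
  \item
    For all $\alpha_1 \geq \dots \geq \alpha_L \geq 0$ there are step
    functions $\varphi_i \geq 0$ on $(0, 1]$ such that $\varphi_i$
    vanishes outside~$X_i$, $\int \varphi_i = \alpha_i \omega_i$, and
    $\sum_i \varphi_i$ is constant.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For each $k$ we partition $(0, 1]$ into sets $Y_{k,1}, \dots, Y_{k,k}$
  with $|Y_{k,i}| = \omega_i / \Omega_k$.
  Start with $Y_{1,1} = (0, 1]$.
  For $k \geq 2$, cut each $Y_{k-1,i}$ at one point so that its left
  portion $Y_{k,i}$ has the required measure, and let $Y_{k,k}$ be the
  union of the right portions.
  Put $X_i = Y_{i,i}$, so that $Y_{k,i} \subseteq X_i$ for all
  $k \geq i$.
  Fewer than $L^2$ cuts are made in total, which bounds the number of
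  intervals.

  Part~1 holds because
  $|X_i| = 1 - \Omega_{i-1}/\Omega_i \leq \ln(\Omega_i/\Omega_{i-1})$
  for $i \geq 2$.
  For part~2, let $\alpha_{L+1} = 0$ and
  \[
    \varphi_i \;=\; \sum_{k \geq i} (\alpha_k - \alpha_{k+1})\,
      \Omega_k\, \mathbf{1}_{Y_{k,i}}\,.
  \]
  Its integral telescopes to $\alpha_i \omega_i$, and at every point we
  have $\sum_i \varphi_i = \sum_k (\alpha_k - \alpha_{k+1}) \Omega_k$.
\end{proof}

\section{Balanced tree codings}

\subsection{Parameters and addresses}

From now on $n$ is sufficiently large and $\lambda = \lceil \lg n \rceil$.
We make no attempt to optimise the exponents in the following choices:
\begin{gather*}
  p = \lambda^3, \qquad q = 12(\lambda + 1), \qquad
  c = 8\lambda^{16}, \qquad u = \lambda^{34}, \\
  b = \lambda^{35}, \qquad a = \lambda^{52}, \qquad
  \mu = 2\lambda^4 a, \qquad g = \lceil \lg a \rceil + 2\,.
\end{gather*}
Let $h \leq \lambda$ be the integer for which $M = n/2^h$ satisfies
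$\lambda^{68} \leq M < 2\lambda^{68}$.

An \emph{address} is a binary string of length at most~$h$.
It is a \emph{leaf} address if its length is~$h$, and \emph{inner}
otherwise.
Each inner address will hold $p + q$ vertices and each leaf address will
hold~$u$.
The number of vertices held at or below an address of length~$d$ is
then~$k_d$, where
\[
  k_h = u, \qquad k_d = p + q + 2k_{d+1}\,.
\]
Note that $2^{h-d} u \leq k_d \leq 2^{h-d+1} u$, and hence
$6n/a + g < k_0 \leq n/2 - g$.

The vertices not held at addresses, except for $g$ special ones, will lie
on a line of length $N = n - k_0 - g$.
We associate the real interval $(0, N]$ with the empty address, and the
left and right halves of the interval $I_y$ of an inner address $y$ with
$y0$ and $y1$.
The interval of a leaf address has length $m = N/2^h$, and
$M/2 \leq m \leq M$.

\subsection{Nodes and atoms}

We first reduce a tree to a weighted forest of exactly the size that the
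addresses can hold.

\begin{lemma}[Reduction]
  \label{lemma:reduction}
  The vertices of every $n$-vertex tree $T$ can be partitioned into
  \begin{itemize}
  \item a set $U$ of $g$ vertices,
  \item \emph{nodes} of one or two vertices each (\emph{singles} and
    \emph{pairs}), with $k_0$ vertices in total, and
  \item \emph{atoms} of at most $a$ vertices each,
  \end{itemize}
  and every atom can be given a node as its \emph{owner}, so that:
  \begin{enumerate}
  \item every edge leaving an atom ends in $U$ or in its owner;
  \item the nodes form a forest, two nodes being adjacent if an edge of
    $T$ joins them;
  \item at most $4n/a$ nodes own an atom, and every pair owns exactly
    one.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Root $T$.
  While more than $a$ vertices remain, select a lowest vertex whose
  remaining subtree has more than $a$ vertices, and discard that subtree.
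  Let $S$ be the closure of the selected vertices under lowest common
  ancestors.
  Then $1 \leq |S| \leq 2n/a - 1$, and each component of $T - S$ has at
  most $a$ vertices.
  A component has at most one edge going up to~$S$.
  It also has at most one edge going down to~$S$, since the lower ends of
  two such edges would have their lowest common ancestor in the
  component.
  In particular, at most $|S|$ components have two edges to~$S$.

  Make every vertex of $S$ a single.
  A component with one edge to $S$ becomes an atom, owned by the end of
  that edge in~$S$.
  In a component with two edges to $S$, the one or two ends of those
  edges inside the component form a node.
  The rest of the component, if non-empty, becomes an atom owned by that
  node.
  So far the nodes have at most $3|S| \leq 6n/a$ vertices.

  Next we turn vertices of atoms into singles, one atom after another,
  until the nodes have exactly $k_0 + g$ vertices.
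  Within an atom we follow the order from
  Lemma~\ref{lemma:halving}(1).
  At most one atom $A$ is converted only in part.
  If there is one, move to $U$ the vertices of its owner and the at most
  $\lg a$ converted vertices of $A$ that have an unconverted neighbour
  in~$A$.
  In either case, complete $U$ to size $g$ with converted vertices.
  The remainder of $A$ and the other atoms of its former owner now have
  outside neighbours only in~$U$; we give them all to one arbitrary
  single.
  Finally, split every pair that owns no atom into two singles.

  Property~1 holds by construction, and property~3 holds because at most
  $2|S| + 1$ nodes own an atom.
  Each remaining pair comes from a component of $T - S$ whose other
  vertices still form its atom.
  The graph of nodes is a subgraph of the tree obtained from $T$ by
  contracting those components, which gives property~2.
\end{proof}

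Fix a tree $T$ and such a partition.
The \emph{weight} $w(v)$ of a node $v$ is the total size of its atoms,
and the weight of a set of nodes is the sum of their weights.
All nodes together weigh~$N$.
A node is \emph{loaded} if its weight is positive.
Every pair is loaded and weighs at most~$a$, and at most
$4n/a \leq c\, 2^h$ nodes are loaded.

\subsection{Balanced codings}

Suppose that every node has been given an address, and let $C_y$ be the
set of nodes whose addresses start with~$y$.
Suppose also that the nodes with an inner address $y$ are divided into a
set $H_y$ of \emph{heavy} nodes and a set $Q_y$ of \emph{separating}
nodes, and that the weight of each $v \in Q_y$ is split into non-negative
real \emph{shares} $w_0(v) + w_1(v) = w(v)$.
We call this a \emph{balanced coding} if the following conditions hold.
\begin{enumerate}
\item[(B1)]
  Adjacent nodes have comparable addresses.
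\item[(B2)]
  For every inner address $y$, the set $H_y$ consists of $p$ singles of
  largest weight among the singles in~$C_y$.
  The nodes of $Q_y$ have $q$ vertices in total, and at most $q/4$ of
  these nodes are loaded.
\item[(B3)]
  The nodes at each leaf address have $u$ vertices in total, and at most
  $c$ of these nodes are loaded.
\item[(B4)]
  For every inner address $y$ and $i \in \{0, 1\}$, we have
  \[
    w(C_{yi}) + \sum_{v \in Q_y} w_i(v) \;=\;
    \frac{w(C_y) - w(H_y)}{2}\,.
  \]
\end{enumerate}

\begin{lemma}[Balanced tree coding]
  \label{lemma:coding}
  The nodes have a balanced coding.
\end{lemma}

\begin{proof}
  We construct the sets $C_y$ by induction on $d = |y|$, maintaining that
  $C_y$ has exactly $k_d$ vertices and at most $c\, 2^{h-d}$ loaded
  nodes.
  This holds for the empty address, and for $d = h$ it is~(B3).

  Let $y$ be inner.
  At least $(u - 2c) 2^{h-d} \geq p$ nodes of $C_y$ are unloaded singles,
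  so we can choose $H_y$ as in~(B2).
  List the nodes of $C_y \setminus H_y$ by Lemma~\ref{lemma:halving}(1),
  and represent the $j$-th of them by the interval $(j-1, j]$.
  Define three step functions, whose values on the interval of a node are
  its number of vertices, its weight, and the indicator of its being
  loaded.
  By the Hobby--Rice theorem (Theorem~\ref{theorem:hr}), at most three
  cuts divide the list into sides $0$ and $1$ so that each function has
  the same integral over both sides.

  For each cut $\xi$, put into $Q_y$ the node number $\lceil \xi \rceil$,
  and every earlier node that has a neighbour later than node number
  $\lceil \xi \rceil$.
  These are at most $3(\lambda + 1) = q/4$ nodes, with at most $q/2$
  vertices.
  The share $w_i(v)$ of such a node is the part of its weight that lies
  on side~$i$.
  Every other node lies wholly on one side.
  No two of them on different sides are adjacent, since a cut lies
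  between them and the earlier one would have been put into~$Q_y$.

  Each side originally had $(k_d - p)/2 = k_{d+1} + q/2$ vertices, so the
  nodes remaining on it have at least $k_{d+1}$ vertices.
  At most $c\, 2^{h-d-1}$ of these nodes are loaded, and the loaded ones
  have at most $c\, 2^{h-d} \leq k_{d+1}$ vertices.
  We can therefore move unloaded singles from side $i$ to $Q_y$ until
  exactly $k_{d+1}$ vertices remain.
  Let $C_{yi}$ be the set of remaining nodes.
  Now $Q_y$ has exactly $q$ vertices, and (B4) holds because the weight
  was bisected.
  Condition (B1) holds because no edge joins $C_{y0}$ and $C_{y1}$, for
  any~$y$.
\end{proof}

Fix a balanced coding and a leaf address~$z$.
A node is \emph{above} $z$ if its address $y$ is a proper prefix of~$z$.
If such a node $v$ is heavy, let $\rho_v = w(v)/|I_y|$.
If it is separating and $yi$ is a prefix of~$z$, let
$\sigma_v = w_i(v)/|I_{yi}|$.
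Write $\rho$ and $\sigma$ for the respective sums over all nodes
above~$z$.

\begin{lemma}[Separating nodes are light]
  \label{lemma:densities}
  For every leaf address $z$, we have $\rho + \sigma + w(C_z)/m = 1$ and
  $\sigma \leq q/p$.
\end{lemma}

\begin{proof}
  Dividing (B4) by $|I_{yi}| = |I_y|/2$ gives
  \[
    \frac{w(C_y)}{|I_y|} \;=\;
    \sum_{v \in H_y} \rho_v + \sum_{v \in Q_y} \sigma_v +
    \frac{w(C_{yi})}{|I_{yi}|}\,.
  \]
  The left-hand side is $1$ for the empty address, so the first claim
  follows by summing over the proper prefixes $y$ of~$z$.

  Let $\theta_y$ be the least weight in~$H_y$.
  A single in $Q_y$ weighs at most $\theta_y$, and a pair at most~$a$.
  Hence by~(B2),
  \[
    \sigma \;\leq\; \sum_y \frac{q}{4} \cdot
      \frac{\theta_y + a}{|I_y|/2}
    \;\leq\; \frac{q}{2} \left(\frac{\rho}{p} + \frac{a}{m}\right)
    \;\leq\; \frac{q}{p}\,.
  \]
  Here we used $p\, \theta_y \leq w(H_y)$, then
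  $\sum_y 1/|I_y| \leq 1/m$, and finally $\rho \leq 1$ and
  $a/m \leq 1/p$.
\end{proof}

\subsection{Layouts}
\label{section:layouts}

Where should the atoms go?
We first mark out some regions of the line, independently of~$T$.

Let $L = ph \leq \lambda^4$.
For $0 \leq d < h$ and $1 \leq j \leq p$, put $\omega_{pd+j} = 2^d$, and
let $X_1, \dots, X_L$ be the sets from Lemma~\ref{lemma:sharing}.
Since $\omega_1 = 1$ and $\Omega_L \leq p\, 2^h \leq n$, we have
\begin{equation}
  \label{equation:harmonic}
  \sum_{i=1}^L |X_i| \;\leq\; 1 + \ln n\,.
\end{equation}
Let $r = 2q/p < 1$.
For a leaf address $z$, let $R_z$ be the initial subinterval of $I_z$ of
length $rm$, and let $o_z$ be the midpoint of $I_z$ rounded up to an
integer.
Identify each of $R_z$ and $I_z \setminus R_z$ with $(0, 1]$ by an
increasing affine map, and let $X_{z,i}$ be the union of the two
resulting copies of~$X_i$.
It has measure $m |X_i|$ and consists of at most $2L^2$ intervals.

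Now return to~$T$.
Number the nodes of each $H_y$ from $1$ to $p$ in non-increasing order of
weight, and say that the $j$-th has \emph{rank} $p|y| + j$.
The heavy nodes above a leaf address have ranks $1, \dots, L$, and
by~(B2) their weights do not increase with rank.

A loaded node at a leaf address $z$ is \emph{short} if it weighs less
than~$b$, and \emph{long} otherwise.
The atoms of the short nodes at $z$ have at most $cb \leq a$ vertices
altogether.
We merge them into one atom, the \emph{bundle} of~$z$.
A \emph{layout} is a partition of the \emph{positions} $1, \dots, N$ into
intervals, one for each atom and of the same size as that atom.

\begin{lemma}[Layout]
  \label{lemma:layout}
  There is a layout with the following properties.
  \begin{enumerate}
  \item
    For a node of rank $i$ in $H_y$, every position of its atoms is
    within distance $\mu$ of $X_{z,i}$ for some leaf address $z$
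    extending~$y$.
  \item
    For a node in $Q_y$, every position of its atoms is within distance
    $\mu$ of $R_z$ for some leaf address $z$ extending~$y$.
  \item
    For a long node at $z$, the smallest interval of positions containing
    all its atoms is within distance $\mu$ of $I_z$ throughout.
    These intervals are disjoint for distinct long nodes at~$z$.
  \item
    Every position of the bundle of $z$ is within distance $a$ of~$o_z$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In this proof each non-empty bundle has a new owner of its own, which
  replaces the short nodes.
  We first treat the atoms as divisible, then round, and finally move the
  bundles into place.

  \medskip\noindent\emph{Densities.}
  We give every owner $v$ a step function $f_v \geq 0$ on $(0, N]$ with
  $\int f_v = w(v)$, so that $\sum_v f_v = 1$ everywhere.
  Consider a leaf address~$z$.
  Let $\tau m$ be the size of its bundle and $\gamma m$ the total weight
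  of its long nodes.
  By Lemma~\ref{lemma:densities} we have
  $\rho + \sigma + \tau + \gamma = 1$ and $\sigma/r \leq 1/2$.
  Also $\tau \leq a/m < 1/2$.

  The owner of the bundle gets density $\tau$ on all of~$I_z$.
  A separating node $v$ above $z$ gets density $\sigma_v / r$ on~$R_z$.
  The density that is left over is
  \[
    \kappa(x) =
    \begin{cases}
      1 - \tau - \sigma/r & \text{if } x \in R_z, \\
      1 - \tau            & \text{if } x \in I_z \setminus R_z.
    \end{cases}
  \]
  It is positive and its average over $I_z$ is $\rho + \gamma$.

  Let $v_1, \dots, v_L$ be the heavy nodes above $z$ in order of rank,
  and let $\alpha_i = w(v_i)/N$.
  This sequence is non-increasing and $\alpha_i \omega_i = \rho_{v_i}$.
  Take the functions $\varphi_i$ from Lemma~\ref{lemma:sharing}, whose
  constant sum is~$\rho$, and copy them onto $R_z$ and onto
  $I_z \setminus R_z$ by the affine maps.
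  Give $v_i$ the density $\varphi_i \kappa / (\rho + \gamma)$ on~$I_z$.
  It vanishes outside $X_{z,i}$.
  Since $\kappa$ is constant on each of the two parts, its integral is
  $m \rho_{v_i}$.

  What remains is the density $\gamma \kappa / (\rho + \gamma)$, with
  integral $\gamma m$.
  If $\gamma > 0$, cut $I_z$ into consecutive intervals on which its
  integrals are the weights of the long nodes at $z$, and give each long
  node that density on its own interval.
  All densities not specified are zero.
  Summing over the leaf addresses below a heavy or separating node shows
  that it too receives exactly its weight.

  \medskip\noindent\emph{Rounding.}
  Let $F_v(x) = \int_0^x f_v$, so that $\sum_v F_v(x) = x$.
  List the atoms of each owner $v$ in any order.
  For an atom $A$ of $v$, let $\beta(A)$ be $|A|/2$ plus the total size of
  the earlier atoms of~$v$, and let $x(A)$ be the least $x$ with
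  $F_v(x) = \beta(A)$.
  This point lies in the closure of the support of $f_v$, and it
  increases strictly along the list of~$v$.
  Lay out all atoms in order of $x(A)$, breaking ties arbitrarily.

  Fix an atom $A$ and put $x = x(A)$.
  For every owner $v$, let $G_v$ be the total size of its atoms laid out
  before~$A$.
  These atoms form an initial segment of the list of~$v$.
  They satisfy $\beta \leq F_v(x)$, and the other atoms of $v$ satisfy
  $\beta \geq F_v(x)$.
  Hence $|G_v - F_v(x)| \leq a/2$, and $G_v = F_v(x)$ unless
  $0 < F_v(x) < w(v)$.
  If $x \in I_z$ then that exception can only apply to the nodes
  above~$z$, to the owner of the bundle of~$z$, and to one long node.
  These are at most $(p + q)h + 2 \leq 2\lambda^4$ owners.
  The atom $A$ starts at position $1 + \sum_v G_v$, so all its positions
  are within distance $\lambda^4 a + a$ of $x(A)$.

  For an atom of a long node, $x(A)$ lies in the interior of the interval
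  given to that node.
  So the atoms of distinct long nodes at $z$ are not interleaved.

  \medskip\noindent\emph{Centring.}
  If $A$ is the bundle of $z$ then $x(A)$ is the midpoint of~$I_z$.
  If $A$ lies to the left of $o_z$, swap it with the next atom repeatedly
  until its last position is at least~$o_z$.
  Proceed symmetrically if it lies to the right.
  Each swap moves $A$ by at most~$a$, so property~4 holds afterwards.
  The swaps take place within distance $\mu + 2a$ of $o_z$, which is much
  less than $m/2$, so those for different leaf addresses do not interact.
  Every other atom thus moves at most once, by at most~$a$, and the order
  of those atoms is unchanged.
  Since $\lambda^4 a + 2a \leq \mu$, properties 1--3 follow.
\end{proof}

\section{Universal graph}

\subsection{Graph design and correctness}

The graph $G_n$ is defined in Table~\ref{table:graph}.
It uses only the parameters and the regions of
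Section~\ref{section:layouts}, so it does not depend on the tree.

\begin{table}[t]
  \fbox{\parbox{0.97\columnwidth}{
  The vertices are $g$ \emph{special} vertices, the \emph{positions}
  $1, \dots, N$, and $k_0$ \emph{seats}.
  Every inner address $y$ has $p$ heavy seats, of ranks
  $p|y| + 1, \dots, p|y| + p$, and $q$ separating seats.
  Every leaf address has $u$ seats.
  The edges are as follows.
  \begin{enumerate}
  \item
    Every special vertex is joined to all other vertices.
  \item
    Two seats are joined if their addresses are comparable.
  \item
    Positions $x \neq x'$ are joined if
    $|x - x'| < \min\{a,\, 8 \max\{\nu(x), \nu(x')\}\}$.
  \item
    The heavy seat of rank $i$ at $y$ is joined to the positions within
    distance $\mu$ of $X_{z,i}$, for all leaf addresses $z$
    extending~$y$.
  \item
    Every separating seat at $y$ is joined to the positions within
    distance $\mu$ of $R_z$, for all leaf addresses $z$ extending~$y$.
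  \item
    At every leaf address $z$, there are $2c$ \emph{central} seats, joined
    to the positions within distance $a$ of~$o_z$.
  \item
    At every leaf address $z$, for every integer $j \geq 0$ with
    $2^j b \leq 2M$ and every multiple $x$ of $2^j b$ within distance
    $\mu$ of $I_z$, two further seats are reserved for $(j, x)$.
    They are joined to the positions within distance $2^{j+1} b$ of~$x$.
  \end{enumerate}
  }}
  \caption{The universal graph $G_n$}
  \label{table:graph}
\end{table}

There are enough seats for rules 6 and~7.
Indeed, $m + 2\mu + 1 \leq 2M$, so each $j$ gives at most $4M/(2^j b)$
values of~$x$.
The two rules therefore need at most $2c + 16M/b \leq u$ seats at each
leaf address.

\begin{theorem}[Universality]
  \label{theorem:universality}
  The graph $G_n$ has exactly $n$ vertices, and it contains every tree
  with $n$ vertices.
\end{theorem}

\begin{proof}
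  The number of vertices is $g + N + k_0 = n$.
  Given a tree $T$, apply Lemmas \ref{lemma:reduction},
  \ref{lemma:coding} and~\ref{lemma:layout}.

  Map $U$ to the special vertices.
  Map each atom, a bundle counting as one, onto its interval in the
  layout by Lemma~\ref{lemma:halving}(2).
  At an inner address, map the heavy nodes to the heavy seats of the same
  ranks, and the $q$ vertices of the separating nodes to the separating
  seats.

  At a leaf address $z$, map the at most $2c$ vertices of the short nodes
  to central seats.
  For a long node, let $J$ be its interval from
  Lemma~\ref{lemma:layout}(3).
  We have $b \leq |J| \leq 2M$, so we can choose $j \geq 0$ with
  $2^j b \leq |J| < 2^{j+1} b$, and a multiple $x$ of $2^j b$ in~$J$.
  Map the one or two vertices of the node to the seats reserved for
  $(j, x)$, which are adjacent to all of~$J$.
  Distinct long nodes at $z$ get distinct values of $x$, since their
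  intervals are disjoint.
  By~(B3), the unloaded singles at $z$ fill the remaining seats exactly.

  This map is a bijection, and we check that it preserves edges.
  Edges that meet $U$ are covered by rule~1.
  Edges within or between nodes are covered by rule~2 and~(B1).
  Edges within an atom are covered by rule~3, because an atom occupies at
  most $a$ consecutive positions.
  By Lemma~\ref{lemma:reduction}(1), every other edge joins an original
  atom to its owner.
  If the owner is heavy, separating, short or long, then the edge is
  covered by Lemma~\ref{lemma:layout} and rule 4, 5, 6 or~7,
  respectively.
\end{proof}

\subsection{Graph analysis}

Only rule~4 contributes to the leading term.

\begin{theorem}[Number of edges]
  \label{theorem:edges}
  The graph $G_n$ has at most $n \ln n + O(n \log \log n)$ edges.
\end{theorem}

\begin{proof}
  We go through the rules, counting the edges of rules 4--7 separately
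  for each of the $2^h = n/M$ leaf addresses.
  At most $\ell + 2\mu + 1$ integers are within distance $\mu$ of an
  interval of length~$\ell$.
  \begin{enumerate}
  \item
    There are at most $gn = O(n \log \log n)$ such edges.

  \item
    Charge each edge to an end whose address is at least as long as that
    of the other end.
    A seat is charged at most $u + (p + q)h \leq 2u$ times.
    The total is at most $2u k_0 \leq 4u^2 2^h \leq 4n$, since
    $u^2 \leq M$.

  \item
    At most $n/2^j$ positions have $\nu(x) = 2^j$, so the number of edges
    is at most
    \[
      \sum_{j \geq 0} \frac{n}{2^j} \cdot 2 \min\{a, 2^{j+3}\}
      \;=\; O(n \log a) \;=\; O(n \log \log n)\,.
    \]

  \item
    Exactly one heavy seat of each rank is above a leaf address.
    By~(\ref{equation:harmonic}), that address accounts for at most
    \[
      \sum_{i=1}^L \big(m |X_i| + 2L^2 (2\mu + 1)\big)
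      \;\leq\; M \ln n + O(M)
    \]
    edges, since $L^3 \mu \leq 2\lambda^{68} \leq 2M$.

  \item
    A leaf address accounts for at most $qh (rm + 2\mu + 1)$ edges.
    This is $O(M)$, since $qhr \leq 2q^2 \lambda / p = O(1)$ and
    $qh\mu = O(\lambda^{58})$.

  \item
    A leaf address accounts for at most $2c(2a + 1) = O(M)$ edges.

  \item
    For each $j$, a leaf address accounts for at most
    \[
      2 \cdot \frac{4M}{2^j b} \cdot (2^{j+2} b + 1) \;=\; O(M)
    \]
    edges, and there are $O(\log M) = O(\log \log n)$ values of~$j$.
    \qedhere
  \end{enumerate}
\end{proof}

Theorems \ref{theorem:universality} and~\ref{theorem:edges} give the
upper bound in Theorem~\ref{theorem:main}.

\section{Lower bound}

The matching bound $n \ln n - O(n)$ is not new~\cite{GLST25}.
We include a short argument, which places no restriction on the number of
vertices.

\begin{lemma}[Lower bound]
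  Every graph that contains all trees with $n$ vertices has at least
  $n \ln n - 2n$ edges.
\end{lemma}

\begin{proof}
  We choose vertices $v_1, \dots, v_n$ in turn.
  For each $k$, some $n$-vertex tree contains $k$ disjoint stars with
  $\lfloor n/k \rfloor$ vertices each, and hence so does the graph.
  One of those stars avoids $v_1, \dots, v_{k-1}$.
  Let $v_k$ be its centre.
  The edges of that star meet $v_k$ and no earlier chosen vertex, so the
  stars selected for different $k$ share no edge.
  The graph therefore has at least
  \[
    \sum_{k=1}^n \big(\lfloor n/k \rfloor - 1\big)
    \;\geq\; n \ln n - 2n
  \]
  edges.
\end{proof}

This completes the proof of Theorem~\ref{theorem:main}.

\section*{Appendix}

\subsection*{Simultaneous bisection}

The only non-elementary fact that we use is the following theorem, which
is applied with $k = 3$ in the proof of Lemma~\ref{lemma:coding}.

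\begin{theorem}[Hobby and Rice~\cite{HR65}]
  \label{theorem:hr}
  For any $k$ integrable real functions on a bounded interval, one can
  cut the interval at no more than $k$ interior points, and divide the
  resulting subintervals into two groups, so that each of the functions
  has the same integral over both groups.
\end{theorem}

\end{document}
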